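# The sharp regularity threshold in the central limit theorem for β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and every regular one-cut analytic potential, we determine the Sobolev spaces on which the central limit theorem for linear eigenvalue statistics holds. It holds on $H^s$ if and only if $s\ge 1/2$ when β < 4, $s>1/2$ when β = 4, and $s\ge 1-2/\beta$ when β > 4. The test functions may be rough at the spectral edges. This proves Johansson's finite-variance conjecture for β < 4, in particular for orthogonally and unitarily invariant matrix models, and disproves it for every β ≥ 4.

## 1. Introduction

Let $(\lambda_1,\dots,\lambda_N)\in\mathbb R^N$ have density
$$p(\lambda)=Z_N^{-1}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-\frac{\beta N}{2}\sum_i V(\lambda_i)},$$
and put $X(f)=\sum_i f(\lambda_i)$. We make the standard assumptions of [BMP].

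* $V$ is real analytic on $\mathbb R$.
* For $x$ larger than some $M_0$, we have $V'(x)\ge c>0$ and $\sup_{M_0\le y\le x}V'(y)/y\le CV(x)$. The same holds for $V(-x)$.
* The equilibrium measure $\mu$ is supported on one interval $[A,B]$. Its density $\varrho$ is $\sqrt{(x-A)(B-x)}$ times a function positive on $[A,B]$.
* The function $V(x)/2-\int\log|x-t|\,d\mu(t)$ attains its minimum only on $[A,B]$.

For smooth real $f$, the variable $X(f)-\mathbb EX(f)$ converges to a Gaussian with variance
$$\sigma^2(f)=\frac1{2\beta}\sum_{k\ge1}k f_k^2,\qquad f_k=\frac2\pi\int_0^\pi f\Big(\frac{A+B}2+\frac{B-A}2\cos t\Big)\cos kt\,dt .$$
Johansson proved this for polynomial $V$. He conjectured that finiteness of $\sigma^2(f)$ is the only regularity needed [J, Remark 2.5].

### Previous results

Shcherbina [S1] proved the theorem for β = 1, even analytic $V$ and $f\in C^1$. For general $V$ and β see [BG, S2, BLS, AHMP]; these results all require at least one derivative of $f$. For the GUE, the conjecture was proved for bounded $f$ by Kopel [K], after work of Sosoe and Wong [SW]. For the GOE, Landon and Sosoe [LS] reached $f\in H^{1/2+\varepsilon}$ supported in the bulk. The preprint [Z], discussed below, states the same bulk result for all Gaussian β-ensembles.

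For the circular ensembles, exact formulas give more. There $H^{1/2}$ suffices for β ≤ 2 [JM, G], and it does not suffice for β = 4 [JM, L].

### The result

Put $s_\beta=\max(1/2,\,1-2/\beta)$. Call $s\ge0$ *admissible* if $s\ge s_\beta$ and $(\beta,s)\ne(4,1/2)$.

**Theorem.** Let β > 0 and let $V$ be as above.

**(i)** Let $s$ be admissible and $K\subset\mathbb R$ compact. There is a constant $C$ such that, for every real $f\in H^s(\mathbb R)$ supported in $K$ and every $N$,
$$\operatorname{Var}X(f)\le C\|f\|_{H^s}^2. \tag{1.1}$$
Moreover $\operatorname{Var}X(f)\to\sigma^2(f)$, and $X(f)-\mathbb EX(f)$ converges in law to the centered Gaussian with variance $\sigma^2(f)$.

**(ii)** Let $s$ be inadmissible. Every interval $J\subset(A,B)$ of positive length supports some $f\in H^s$ such that $X(f)-c_N$ is not tight for any choice of constants $c_N$. For $0<s<s_\beta$, the same holds with the Hölder space $C^s$ in place of $H^s$.

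The condition $\sigma^2(f)<\infty$ is equivalent to $f\in H^{1/2}(A,B)$. Indeed, when $[A,B]=[-1,1]$,
$$\sigma^2(f)=\frac1{2\beta\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2\frac{1-xy}{\sqrt{1-x^2}\sqrt{1-y^2}}\,dx\,dy,$$
and the last factor is at least 1. The converse follows from (i) by extending $f$.

So for β < 4, every function of finite limiting variance, bounded or not, satisfies the central limit theorem once it is extended past the edges within $H^{1/2}$. Some condition past the edges is needed, because eigenvalues do fall there. By input (b) below, outside a neighborhood of $[A,B]$ it is enough that $f$ be measurable and polynomially bounded. The theorem also shows that $s_\beta$ is the critical Hölder exponent.

For β ≤ 4, part (i) contains the statement of [Z]. For β > 4 and $\varepsilon<1/2-2/\beta$, part (ii) contradicts it. The covariance estimate in [Z, §2.2] uses a relaxation rate of order $N$ for a dynamics whose center of mass relaxes at rate $1/2$.

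### Method

The threshold comes from the *lattice frequency*, at which $f$ oscillates once per particle. The corresponding term $r^{-4/\beta}\cos2\pi r$ in the $\mathrm{Sine}_\beta$ pair correlation was predicted by Haldane and Forrester, and established for β > 2 in [A]. It is absolutely integrable exactly when β < 4.

We decompose $f$ in frequency, as in [SW, LS], and use two arguments.

* **Below the lattice frequency**, the ratio of the characteristic polynomial at two conjugate points has modulus one and satisfies a linear differential equation. Equations of this kind appear in [DL, BH]. Solving the adjoint equation gives an integration-by-parts formula for $X(f)$ that works up to the lattice frequency.
* **Near and above the lattice frequency**, we continue the two-point function analytically. This adapts the complex translations of McBryan and Spencer [MS].

The same differential equation gives the lower bound for β > 4.

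## 2. Preliminaries

We may take $K$ to be an interval containing $[A-1,B+1]$. Constants may depend on $\beta,V,K,s$, but not on $N$. We assume $N$ large; for fixed $N$, (1.1) is immediate because the one-point density is locally bounded.

We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm and sd for the standard deviation. The number of particles in $J$ is $\mathcal N(J)$, and $\rho_1,\rho_2$ are the correlation functions. Fix a smooth even cutoff $\theta$, nonincreasing on $\mathbb R_+$, equal to 1 on $[-\frac12,\frac12]$ and supported in $[-1,1]$.

Set $W=NV$ and $d(z)=\min(|z-A|,|z-B|)$, and define
$$G(z)=\sum_i\frac1{z-\lambda_i},\qquad Q(z)=\sum_i\frac{W'(z)-W'(\lambda_i)}{z-\lambda_i},\qquad H_v(z)=\sum_i\frac{v'(\lambda_i)}{z-\lambda_i}.$$
Let $G_0,Q_0$ be obtained from $G,Q$ by replacing $\sum\delta_{\lambda_i}$ with $N\mu$. Put
$$M=G-G_0,\qquad D=W'-2G_0,\qquad b(x)=2\pi N\varrho(x),\qquad \xi(x)=\int_A^xb .$$
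In the variable $\xi$, the lattice frequency is 1.

The following facts are standard [BMP, §2.1].

* We have $G_0^2-W'G_0+Q_0=0$.
* Near $[A,B]$ we have $|D|\asymp N\sqrt d$. The function $b^2=-D^2=4Q_0-W'^2$ is holomorphic and $O(N^2)$ there.
* On discs $|z-x|\le c\,d(x)$ with $x\in(A,B)$, the function $b$ is holomorphic, $|b^{(j)}(z)|\lesssim b(x)d(x)^{-j}$, and $G_0=(W'\mp ib)/2$ for $\pm\operatorname{Im}z>0$.

We use three published inputs. Here $z=x+i\eta$ with $x\in K$ and $0<|\eta|\le\eta_0$, where $\eta_0$ is a small constant.

**(a) Local law** [BMP, Theorem 1.1 and Remark 1.2]. For $q\ge1$ we have $\|M(z)\|_q\le Cq^2/|\eta|$. If $x\in[A,B]$, then also
$$\|M(z)\|_q\le C\sqrt q/|\eta|+Cq/\sqrt{d(z)}.$$

**(b) Tails** [BMP, Corollary 1.6 and §2.1]. For $0\le t\le N^{2/3}$, the probability that some particle is farther than $tN^{-2/3}$ from $[A,B]$ is at most $Ce^{-ct^{3/4}}$. Also $\rho_1(x)\le Ne^{-cNV(x)}$ for large $|x|$.

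**(c) Smooth test functions** [S2, BLS]. For $f\in C_c^\infty$, the Laplace transform of $X(f)-N\int f\,d\mu$ converges to that of a Gaussian with variance $\sigma^2(f)$.

By (c), the uniform boundedness principle and (b),
$$\Big\|X(h)-N\int h\,d\mu\Big\|_q\lesssim_q1,$$
uniformly over families of $h$ that are bounded in $C^\infty_{\rm loc}$ and satisfy $|h|\lesssim1+|V|$. In particular $\|Q-Q_0\|_q\lesssim_q N$.

By (a) and Cauchy's estimate, $\|M'(z)\|_q\lesssim_q\eta^{-2}$. For $y>0$ we also have
$$\|\operatorname{Im}G(x+iy)\|_q\lesssim_q y^{-1}+N\sqrt{d(x)+y},\qquad \mathcal N([x-y,x+y])\le2y\,|\operatorname{Im}G(x+iy)|. \tag{2.1}$$

Let $F(\lambda)$ be smooth and bounded, with bounded derivatives. Integrating $\sum_i\partial_i\big(Fp/(z-\lambda_i)\big)$ gives the loop equation
$$\mathbb E[F\,\mathcal D(z)]=\frac2\beta\,\mathbb E\sum_i\frac{\partial_iF}{z-\lambda_i}, \tag{2.2}$$
where
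$$\mathcal D=W'G-G^2-(1-\tfrac2\beta)G'-Q=DM-M^2-(1-\tfrac2\beta)G'-(Q-Q_0).$$

**Lemma 1.** For $x\in K$, $\rho_1(x)\lesssim N\sqrt{d(x)+N^{-2/3}}$.

*Proof.* Call the right side $1/y$, and put $z=x+iy$ and $J=(x-y,x+y)$. The bounds above give $\|\mathcal D(z)\|_2\lesssim y^{-2}$ and $\|\mathcal N(J)\|_2\lesssim1$. Taking $F=X(u)$ with $u\in C_c^\infty(J)$ in (2.2) gives
$$\Big|\int u'(t)\frac{\rho_1(t)}{z-t}\,dt\Big|\lesssim y^{-2}\sup|u|.$$
So the continuous function $\rho_1(t)/(z-t)$ has variation $O(y^{-2})$ on $J$. Its mean modulus on $J$ is also $O(y^{-2})$. Hence $\rho_1(x)/y\lesssim y^{-2}$. ∎

## 3. An identity for linear statistics

For $\eta>0$ put $w=x+i\eta$ and $z=x-i\eta$, and define
$$\Theta(x,\eta)=e^{(W(w)-W(z))/2}\prod_i\frac{z-\lambda_i}{w-\lambda_i}.$$
Note that $|\Theta|=1$. Define an operator and its transpose by
$$\mathcal L=(\partial_x+i\partial_\eta)^2+b(z)^2-\frac{4i}{\beta\eta}\partial_x,\qquad \mathcal L^t=(\partial_x+i\partial_\eta)^2+b(z)^2+\frac{4i}{\beta\eta}\partial_x .$$

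**Lemma 2.** Let $Y=X(v)+\text{const}$, with $v\in C_c^\infty$ real. For $x\in(A,B)$,
$$|\mathbb E[Y\mathcal L\Theta]|\lesssim\mathbb E|H_v(w)|+N\|Y\|_2 .$$

*Proof.* We have
$$\sum_i\frac{\partial_i\Theta}{z-\lambda_i}=\Theta\Big(G'(z)-\frac{G(z)-G(w)}{z-w}\Big).$$
So (2.2) with $F=Y\Theta$ reads
$$\mathbb E\Big[Y\Theta\Big((G^2+G'-W'G+Q)(z)-\frac2\beta\frac{G(z)-G(w)}{z-w}\Big)\Big]=-\frac2\beta\mathbb E[\Theta H_v(z)].$$
Now $2\partial_z=\partial_x+i\partial_\eta$, $\partial_z+\partial_w=\partial_x$ and $z-w=-2i\eta$. Also
$$\frac{\partial_z^2\Theta}\Theta=\Big(G-\frac{W'}2\Big)^2+G'-\frac{W''}2,\qquad \frac{\partial_x\Theta}\Theta=G(z)-G(w)-\frac{W'(z)-W'(w)}2 .$$
Therefore the left side of the loop equation equals $\mathbb E[Y(\frac14\mathcal L\Theta+e\Theta)]$, where
$$e=(Q-Q_0)(z)+\frac{W''(z)}2-\frac1\beta\frac{W'(z)-W'(w)}{z-w}.$$
Since $\|e\|_2\lesssim N$ and $|H_v(z)|=|H_v(w)|$, the lemma follows. ∎

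Call $\varphi(x,\eta)$ a *test kernel* if it has the following properties.

* It has compact support in $(A,B)\times[0,\eta_0)$ and is smooth for $\eta>0$.
* The function $\mathcal L^t\varphi$ is integrable.
* As $\eta\to0$, $\varphi(\cdot,\eta)\to\varphi^0$ and $\eta\varphi_\eta(\cdot,\eta)\to0$ in $C_c^\infty$.

**Lemma 3.** For a test kernel $\varphi$,
$$4\pi X(\varphi^0)=\iint(\Theta-1)\mathcal L^t\varphi-\iint\varphi\,\mathcal L\Theta-2i\int\varphi^0M(x-i0)\,dx+\int\varphi^0b+\iint\varphi\, b(z)^2. \tag{3.1}$$
The second integral is the limit of the integrals over $\eta>\epsilon$. For fixed $N$, this limit is uniform in $\lambda$.

*Proof.* Integration by parts gives
$$\iint_{\eta>\epsilon}\big[\varphi\,\mathcal L(\Theta-1)-(\Theta-1)\mathcal L^t\varphi\big]=\int\big[\varphi\Theta_\eta+(2i\varphi_x-\varphi_\eta)(\Theta-1)\big](x,\epsilon)\,dx .$$
Expand
$$\prod_i\frac{z-\lambda_i}{w-\lambda_i}=\sum_{S\subset\{1,\dots,N\}}(-2i\eta)^{|S|}\prod_{i\in S}\frac1{w-\lambda_i}.$$
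Each of the last products is holomorphic in $w$ and bounded by $\eta^{-|S|}$. Hence its restrictions to horizontal lines are bounded as distributions in $x$, uniformly in $\lambda$ and $\eta$. The same holds for its derivative.

It follows that, as distributions and uniformly in $\lambda$,
$$\Theta-1=O(\eta),\qquad \Theta_\eta=-2iG(x+i0)+iW'(x)+O(\eta).$$
Finally, $G(x+i0)=G(x-i0)-2\pi i\sum\delta_{\lambda_i}$ and $G_0(x-i0)=(W'+ib)/2$. So the limit of $\Theta_\eta$ is $-4\pi\sum\delta_{\lambda_i}-2iM(x-i0)+b$. Let $\epsilon\to0$. ∎

We next solve $\mathcal L^t\varphi=0$ when $b\equiv1$. For $0<\kappa\le2/\beta$ put
$$\psi_\kappa(t)=\int_0^\infty e^{-u}\Big(\frac u{u+2t}\Big)^\kappa du=\int_0^\infty e^{-2tu}\,dF_\kappa(u),\qquad F_\kappa(u)=\Big(\frac u{1+u}\Big)^\kappa .$$
Since $u(1+u)F_\kappa'=\kappa F_\kappa$, we have
$$t(\psi_\kappa''-2\psi_\kappa')=2\kappa\psi_\kappa,\qquad\psi_\kappa(0)=1. \tag{3.2}$$
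Put $\ell(t)=\log(e+1/t)$. The two integral formulas and (3.2) give, uniformly in $\kappa$,
$$|(t\partial_t)^j\psi_\kappa|\lesssim_j\psi_\kappa\le1,\qquad|\psi_\kappa'|+|t\psi_\kappa''|\lesssim\ell(t). \tag{3.3}$$
For $j\ge1$, $(t\partial_t)^j\psi_\kappa\to0$ as $t\to0$. As $t\to\infty$, $\psi_\kappa(t)\sim\Gamma(1+\kappa)(2t)^{-\kappa}$.

By (3.2), for $0<\omega\le1$,
$$\Big[(\partial_\xi+i\partial_t)^2+1+\frac{4i}{\beta t}\partial_\xi\Big]\Big(e^{-i\omega\xi}e^{-(1-\omega)t}\psi_{2\omega/\beta}(t)\Big)=0. \tag{3.4}$$
This solution decays exponentially exactly when $\omega$ is below the lattice frequency.

## 4. Below the lattice frequency

Fix a small constant $L_0>0$ and a large constant $n_0$. Write $b_L=N\sqrt L$ and $n_L=NL^{3/2}$. A *scale* is a number $L=2^{-j}L_0$, $j\ge0$, with $n_L\ge n_0$.

The *shells* of scale $L$ are $A+[L/4,4L]$ and $B-[L/4,4L]$. At scale $L_0$ there is also the central shell $[A+L_0/2,B-L_0/2]$. On a shell of scale $L$ we have $b\asymp b_L$.

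For each shell $I$ fix a smooth $\chi_I$, supported in the interior of $I$, with $|\chi_I^{(j)}|\lesssim L^{-j}$. We take it equal to 1 on $A+[L/2,2L]$, on $B-[L/2,2L]$, or on $[A+L_0,B-L_0]$, respectively. The *edge bumps* of scale $L$ are $\theta(\frac{x-A}{2L})$ and $\theta(\frac{x-B}{2L})$.

Let $k\in[1,n_L]$ be dyadic. An *atom* of scale $L$, frequency $k$ and size $m$ is a real smooth function $u$ such that
$$\|u^{(j)}\|_{L^2}\lesssim m\sqrt L\,(k/L)^j\qquad(0\le j\le3),$$
and such that either $u$ is supported in a shell of scale $L$, or $k=1$ and $u$ is a multiple of an edge bump of scale $L$.

Let $\mathcal A_L=\{z:|\operatorname{Im}z|\le L,\ L/4\le d(z)\le5L\}$. For $L=L_0$, add the points over the central shell with $|\operatorname{Im}z|\le L_0$. Define the seminorm
$$\mathcal H_L(v)=\sup_{0<\eta\le L}\ \min(1,\sqrt{b_L\eta})\Big(\frac1L\int_{x+i\eta\in\mathcal A_L}\mathbb E|H_v(x+i\eta)|^2dx\Big)^{1/2}.$$

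**Lemma 4.** If $v$ is an atom with parameters $(L',k',m')$, then
$$\mathcal H_L(v)\lesssim \frac{b_{L'}k'm'}{\max(L,L')}.$$

*Proof.* Cover the support of $v'$ by $O(n_{L'})$ cells $c$ of length $1/b_{L'}$, and let $v_c=\sup_c|v'|$. By (2.1), $\|\mathcal N(c)\|_2\lesssim1$. Sobolev's inequality on each cell, followed by Cauchy–Schwarz, gives
$$\sum_cv_c^2\lesssim b_{L'}(k'm')^2/L',\qquad\sum_cv_c\lesssim b_{L'}k'm'.$$

Suppose first that $L/L'\notin[1/64,64]$. Then $\mathcal A_L$ is at distance $\gtrsim\max(L,L')$ from the support of $v'$, and the second bound suffices.

Otherwise we use
$$\int_{\mathbb R}|H_v(x+i\eta)|^2dx=\sum_{i,j}\frac{4\pi\eta\,v'(\lambda_i)v'(\lambda_j)}{4\eta^2+(\lambda_i-\lambda_j)^2}\le2\pi\sum_iv'(\lambda_i)^2\,|\operatorname{Im}G(\lambda_i+2i\eta)|.$$
Let $y=\max(\eta,1/b_L)$, and let $x_c$ be the center of $c$. For $\lambda_i\in c$, comparison of Poisson kernels gives
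$$|\operatorname{Im}G(\lambda_i+2i\eta)|\lesssim(y/\eta)\,|\operatorname{Im}G(x_c+iy)|.$$
By (2.1), the expected integral is $\lesssim(y/\eta)\,b_L\sum_c v_c^2$, as required. ∎

**Lemma 5.** If $u$ is an atom with parameters $(L,k,m)$, then for real $v\in C_c^\infty$,
$$|\operatorname{Cov}(X(u),X(v))|\lesssim m\Big[\frac L{b_L}\mathcal H_L(v)+\Big(\frac{k^2}{n_L}+\sqrt L\Big)\operatorname{sd}X(v)\Big].$$

*Proof.* Let $\tilde u(x+i\eta)=(u+i\eta u'-\eta^2u''/2)\,\theta(k\eta/L)$. Then $X(u)=-\pi^{-1}\iint\bar\partial\tilde u\;G$.

The function $\bar\partial\tilde u$ is supported in $\mathcal A_L\cap\{|\eta|\le L/k\}$. Its $L^2(dx)$ norm at height $\eta$ is $\lesssim m\sqrt L(k/L)^3\eta^2$.

On $\mathcal A_L$ we have $|D|\asymp b_L$. So (2.2) with $F=X(v)-\mathbb EX(v)$ gives
$$|\operatorname{Cov}(G(z),X(v))|\lesssim b_L^{-1}\big[\mathbb E|H_v(z)|+(\eta^{-2}+N)\operatorname{sd}X(v)\big].$$
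Integrate this against $|\bar\partial\tilde u|$, using Cauchy–Schwarz in $x$ and $b_LL/k\ge1$. ∎

The error $k^2/n_L$ is too large at high frequencies. The next lemma removes it. We write Fourier integrals as $g(\xi)=\int\hat g(\omega)e^{-i\omega\xi}d\omega$.

**Lemma 6.** Let $I$ be a shell of scale $L$, and let $n=n_L$, $k\ge1$ and $0<\delta\le1/4$. Let $\hat g$ be supported in $[k/n,2k/n]\cap[0,1-\delta]$. Put $m=n^{-1/2}\|g\|_{L^2}$ and $u=\chi_I\operatorname{Re}g(\xi)$. Then for real $v\in C_c^\infty$,
$$|\operatorname{Cov}(X(u),X(v))|\lesssim\delta^{-3}m\Big[\frac L{b_L}\mathcal H_L(v)+\operatorname{sd}X(v)\Big].$$

*Proof.* Put $t=b(x)\eta$ and $\chi=\chi_I(x)\theta(\eta/L)$. Define
$$U(\xi,t)=\int\hat g(\omega)e^{-i\omega\xi}e^{-(1-\omega)t}\psi_{2\omega/\beta}(t)\,d\omega,\qquad \varphi=\chi U+\frac{4i}{\beta b(x)}\,\chi_x\,g(\xi)\,e^{-t}\,t\log t .$$
We shall apply Lemma 3, with $\varphi^0=\chi_Ig(\xi)$.

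*Step 1: the size of $\mathcal L^t\varphi$.* On functions of $(\xi,t)$ we have $\partial_\eta=b\partial_t$ and $\partial_x=b\partial_\xi+(b'/b)\,t\partial_t$. Each derivative of $\chi$ or of $b$ costs a factor $O(1/L)=O(b/n)$. Also $b(z)^2-b(x)^2=O(N^2\eta)=O(b^2t/n)$.

By (3.4), the terms of order $b^2$ in $\mathcal L^t(\chi U)$ cancel. What remains is
$$\frac{4i}{\beta\eta}\chi_x\,g\,e^{-t},$$
plus $O(b^2/n)$ times the sum of the moduli of
$$U,\quad U_\xi,\quad U_t,\quad tU,\quad tU_t,\quad tU_{\xi t},\quad tU_{tt},\quad t^2U_{tt},\quad (U-e^{-t}g)/t .$$
By Plancherel and (3.3), each of these has $L^2(d\xi)$ norm $\lesssim(1+t)^2\ell(t)e^{-\delta t}\|g\|_{L^2}$.

Since $(t\log t)''=1/t$, applying $\mathcal L^t$ to the second term of $\varphi$ gives
$$-\frac{4i}{\beta\eta}\chi_x\,g\,e^{-t}+O\Big(\frac{b^2}n\big(|g|+|g'|+|g''|\big)\ell(t)e^{-t/2}\Big).$$
The two singular terms cancel. We have $dx\,d\eta=b^{-2}d\xi\,dt$, and $\xi(I)$ has length $O(n)$. Cauchy–Schwarz in $\xi$ therefore yields
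$$\iint|\mathcal L^t\varphi|\lesssim\delta^{-3}m. \tag{4.1}$$
With the properties of $\psi_\kappa$ at $t=0$, this shows that $\varphi$ is a test kernel.

*Step 2: the size of $\varphi$.* At fixed $\eta$, the variable $t$ stays in $[T/C,CT]$, where $T=b_L\eta$. On this range,
$$|U(\xi,t)|\le|U(\xi,T)|+\int_{T/C}^{CT}|U_t(\xi,t')|\,dt'.$$
Hence $\|\varphi(\cdot,\eta)\|_{L^2(dx)}\lesssim m\sqrt L\,(1+T)e^{-c\delta T}$.

Let $Y=X(v)-\mathbb EX(v)$. Lemma 2 and Cauchy–Schwarz in $x$ give
$$\Big|\mathbb E\Big[Y\iint\varphi\,\mathcal L\Theta\Big]\Big|\lesssim\delta^{-2}\,\frac{mL}{b_L}\big(\mathcal H_L(v)+N\|Y\|_2\big). \tag{4.2}$$
Here $NL/b_L=\sqrt L\lesssim1$.

*Step 3: the term containing $M$.* Extend $\chi_I$ to the points $x-i\eta$ as $(\chi_I-i\eta\chi_I')\,\theta(\eta/cL)$, with $c$ small. The $\bar\partial$ derivative of this extension is $O(\eta/L^2)$. On its support,
$$|g(\xi(x-i\eta))|\le\|\hat g\|_{L^1}e^{-c'k\eta/L}\lesssim\sqrt k\,m\,e^{-c'k\eta/L}.$$
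Stokes' formula and (a) give
$$\Big\|\int\varphi^0M(x-i0)\,dx\Big\|_2\lesssim L\int_0^\infty\frac\eta{L^2}\cdot\frac1\eta\cdot\sqrt k\,m\,e^{-c'k\eta/L}\,d\eta\lesssim m. \tag{4.3}$$

Multiply (3.1) by $Y$ and take expectations. The deterministic terms vanish, and $|\Theta-1|\le2$. The lemma follows from (4.1)–(4.3). ∎

**Proposition 7.** Consider a finite family of atoms $u_i$ with parameters $(L_i,k_i,m_i)$, with $O(1)$ atoms for each pair $(L,k)$. Suppose that each atom with $k_i>\sqrt{n_{L_i}}$ has the form in Lemma 6, with $m_i\ge\delta^{-3}m$. Then
$$\operatorname{Var}X\Big(\sum_iu_i\Big)\lesssim\sum_ik_im_i^2 .$$

*Proof.* Order the atoms by nondecreasing $k_i$. Put $S_j=\sum_{i\le j}X(u_i)$ and $\alpha_i=\sqrt{k_i}\,m_i$. Then
$$\operatorname{Var}S_j=\sum_{i\le j}\operatorname{Cov}(X(u_i),S_i+S_{i-1}).$$
Apply Lemma 5 to $u_i$ if $k_i\le\sqrt{n_{L_i}}$, and Lemma 6 otherwise. Then apply Lemma 4. With $\Sigma=\max_j\operatorname{sd}S_j$, we obtain
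$$\Sigma^2\lesssim\sum_{l\le i}\frac{\sqrt{L_iL_l}}{\max(L_i,L_l)}\sqrt{\frac{k_l}{k_i}}\,\alpha_i\alpha_l+\Sigma\sum_i\frac{\varepsilon_i}{\sqrt{k_i}}\alpha_i .$$
Here $\varepsilon_i=k_i^2/n_{L_i}+\sqrt{L_i}$ in the first case, and $\varepsilon_i=1$ in the second.

The kernel in the double sum decays geometrically in both dyadic parameters. By Schur's test, that sum is $\lesssim\sum\alpha_i^2$. Also
$$\sum_i\varepsilon_i^2/k_i\lesssim\sum_L\big(n_L^{-1/2}+L\big)\lesssim1.$$
Thus $\Sigma^2\lesssim\sum\alpha_i^2+\Sigma\,(\sum\alpha_i^2)^{1/2}$, which gives the claim. ∎

## 5. Near and above the lattice frequency

We need Gaussian tails for $M$ up to the edge. The second term in (a) gives only exponential tails, so we first prove an overcrowding estimate. The averaging argument is in the spirit of [T].

**Lemma 8.** Let $x\in[A,B]$, $N^{-2}\le y\le1$ and $J=[x-y,x+y]$. If $k\ge C\big(Ny\sqrt{d(x)+y}+\log N\big)$, then $\mathbb P(\mathcal N(J)\ge k)\le e^{-ck^2}$.

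*Proof.* Fix a configuration with $\lambda_1,\dots,\lambda_k\in J$, and put $\zeta_j=\lambda_j+6iy$. Let $\omega_j$ be the harmonic measure of $\hat{\mathbb C}\setminus[A,B]$ at $\zeta_j$. Let $g_j\ge0$ be the value at $\zeta_j$ of the Green function with pole at infinity. The balayage formula says that, for real $t$,
$$\int\log|u-t|\,d\omega_j(u)\ge\log|\zeta_j-t|-g_j,$$
with equality on $[A,B]$.

Replace $\lambda_1,\dots,\lambda_k$ by independent points $u_j\sim\omega_j$. The mean change in $\beta^{-1}\log p$ has three parts.

* Pairs of moved particles contribute at least $\binom k2\log3-(k-1)\sum g_j$.
* Pairs with one moved particle contribute at least $-(N-k)\sum g_j$.
* Let $\mathcal U(\zeta)=\int\log|\zeta-t|\,d\mu(t)$. Since $V/2-\mathcal U$ is minimal on $[A,B]$, the potential contributes at least $N\sum_j\big(g_j-\mathcal U(\zeta_j)+\mathcal U(\lambda_j)\big)$.

The terms in $g_j$ have a nonnegative sum. Moreover $\mathcal U(\zeta_j)-\mathcal U(\lambda_j)\lesssim y\sqrt{d(x)+y}$. So the mean change is at least $k^2/4$.

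The density of $\omega_j$ is $\lesssim y^{-1}((u-A)(B-u))^{-1/2}$. Hence $\int\omega_j\log\omega_j\lesssim\log N$. Jensen's inequality now gives
$$p(\lambda)\le N^{Ck}e^{-\beta k^2/4}\int p(u_1,\dots,u_k,\lambda_{k+1},\dots,\lambda_N)\,du.$$
Integrate over $\lambda\in J^k\times\mathbb R^{N-k}$, and sum over the at most $N^k$ choices of $k$ particles. ∎

**Lemma 9.** Let $x\in(A,B)$, $b=b(x)$, $d=d(x)$ and $1/b\le y\le\min(d,\eta_0)$. Then, uniformly in $q\ge1$,
$$\|M(x+iy)\|_q\lesssim\sqrt q\;b\,(by)^{-1/3}.$$

*Proof.* Put $n=bd$, so that $n\ge by\ge1$. We have
$$|M(x+iy)|\lesssim N+\sum_{Y=2^jy\le1}Y^{-1}\mathcal N([x-Y,x+Y]).$$
Lemma 8 then gives $\|M\|_q\lesssim\sqrt q/y+E$, where $E=N+b\log(2+n)+y^{-1}\log N$. Combining this with (a),
$$\|M\|_q\lesssim\sqrt q/y+\min(q/\sqrt d,E)\le\sqrt q\,\big(1/y+(E/\sqrt d)^{1/2}\big).$$
Since $b\asymp N\sqrt d$ and $Nd\gtrsim N^{1/3}$,
$$\frac E{b^2\sqrt d}\lesssim\frac{\log(2+n)}n+\frac1{by}\lesssim(by)^{-2/3}.\qquad∎$$

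Let $R(\tau,\tau')$ be the two-point function of the points $\xi(\lambda_i)$. Thus $R(\xi(x),\xi(x'))=\rho_2(x,x')/(b(x)b(x'))$. Put $\Delta(\tau)=\min(\tau,2\pi N-\tau)$, and note that $\Delta(\xi(x))\asymp b(x)d(x)$.

**Lemma 10.** Given $C_0$, there are constants $r_1,C_1$ with the following property. Put $h(r)=\frac4\beta\log r-C_1$, and suppose that
$$r_1\le r\le C_0\min(\Delta(\tau),|\tau-\tau'|),\qquad r_1\le r'\le C_0\min(\Delta(\tau'),|\tau-\tau'|).$$
Then $h(r),h(r')>0$, and $R$ extends holomorphically to a neighborhood of the closed polydisc with center $(\tau,\tau')$ and radii $h(r),h(r')$. For real $|t|\le h(r)$ and $|t'|\le h(r')$,
$$|R(\tau+it,\tau'+it')|\lesssim(rr')^{2/\beta}.$$

*Proof.* Let $\tau=\xi(x)$, $b=b(x)$ and $d=d(x)$. In this proof, a prime on a point-dependent quantity refers to the second point. Put
$$\alpha=\frac4{\beta b},\qquad y_0=\frac{r_0}b,\qquad y_1=\frac{cr}b .$$
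Choose $c$ so that $y_1$ is a small fraction of each of $d$, $\eta_0$ and $|x-x'|$. The large constant $r_0$ is chosen below, and then $r_1\gg r_0/c$.

*Step 1: continuation.* For real $\tilde x$ with $|\tilde x-x|\le1/b$, let
$$\Psi(\lambda)=\int_{y_0}^{y_1}\frac{y\,dy}{(\lambda-\tilde x)^2+y^2},\qquad \phi=\frac{(\Psi-1)_+}{\log(y_1/y_0)-1}.$$
Then $\phi(\tilde x)=1$, and $\phi$ is supported within distance $y_1$ of $\tilde x$. Consider the map $T(\lambda)=\lambda+\zeta\phi(\lambda)+\zeta'\phi'(\lambda)$.

For small real $\zeta,\zeta'$, a change of variables gives
$$\rho_2(\tilde x+\zeta,\tilde x'+\zeta')=N(N-1)\int p(\lambda)\,\mathcal J\;d\lambda_3\cdots d\lambda_N\,\Big|_{\lambda_1=\tilde x,\ \lambda_2=\tilde x'}, \tag{5.1}$$
where
$$\mathcal J=\prod_{i<j}\Big(\frac{T\lambda_i-T\lambda_j}{\lambda_i-\lambda_j}\Big)^\beta\,\prod_ie^{-\frac\beta2(W(T\lambda_i)-W(\lambda_i))}\,\prod_{i\ge3}\frac{dT}{d\lambda}(\lambda_i).$$
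Put $h_*=\alpha(\log(y_1/y_0)-1)$. For complex $|\zeta|\le h_*$ and $|\zeta'|\le h_*'$, the Lipschitz constant of $T-\mathrm{id}$ is $O(1/r_0)$, hence less than $1/2$. So (5.1), with principal powers, continues $\rho_2$ holomorphically to this polydisc. Continuations to polydiscs with different real centers agree on overlaps.

*Step 2: the cost of an imaginary displacement.* Set
$$\nu(y)=b^{-1}\sup_{|z-x-iy|\le y/2}|M(z)|,\qquad Z=\Big(\int_{y_0}^{y_1}\nu\,\frac{dy}y\Big)^2+\int_{y_0}^{y_1}\nu^2\,\frac{dy}y .$$
Lemma 9 and the mean value inequality give $\|\nu(y)\|_q\lesssim\sqrt q\,(by)^{-1/3}$. Hence $\|Z\|_q\lesssim q\,r_0^{-2/3}$.

We claim that for purely imaginary $\zeta,\zeta'$ in the polydisc,
$$\log|\mathcal J|\le\frac2\beta\log(rr')+C(1+Z+Z'), \tag{5.2}$$
with $C$ independent of $r_0$.

Write $T\lambda=\lambda+ia(\lambda)$, with $a$ real. Using $\log|1+iu|\le u^2/2$ and $\operatorname{Re}W(\lambda+ia)=W(\lambda)+O(Na^2)$, we get
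$$\log|\mathcal J|\le\frac\beta4\sum_{i\ne j}\Big(\frac{a(\lambda_i)-a(\lambda_j)}{\lambda_i-\lambda_j}\Big)^2+\frac12\sum_i\Big(\frac{da}{d\lambda}(\lambda_i)\Big)^2+CN\sum_ia(\lambda_i)^2. \tag{5.3}$$
The function $a$ is a sum of two pieces with separated supports. The first piece is bounded by $\alpha\Psi$, and its increments are bounded by those of $\alpha\Psi$. The second piece is treated in the same way.

Write $z=\tilde x+iy$. We have $|\operatorname{Im}G(z)|\lesssim b(1+\nu(y))$ and $|d\Psi/d\lambda|\le\int|z-\lambda|^{-2}dy$. Therefore, with all integrals over $[y_0,y_1]$,
$$\alpha\sum_i\Psi(\lambda_i)=\alpha\int|\operatorname{Im}G(z)|\,dy\lesssim y_1(1+\sqrt Z),$$
$$\alpha^2\sum_i\Big(\frac{d\Psi}{d\lambda}(\lambda_i)\Big)^2\lesssim\alpha^2\int|\operatorname{Im}G(z)|\,\frac{dy}{y^2}\lesssim1+\sqrt Z,$$
$$N\alpha^2\sum_i\Psi(\lambda_i)^2\lesssim N\alpha^2\int|\operatorname{Im}G(z)|\log\frac{y_1}y\,dy\lesssim\frac{Ny_1}b(1+\sqrt Z)\lesssim1+\sqrt Z .$$
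The last two estimates control the last two sums in (5.3). The first controls the cross terms between the two pieces in the double sum, because $y_1y_1'\le|x-x'|^2$.

It remains to bound the double sum for one piece. Let
$$\Pi(z,w)=\sum_i\frac1{(z-\lambda_i)(w-\lambda_i)}=\frac{G(w)-G(z)}{z-w}.$$
We have $\Psi(\lambda)=-\int\operatorname{Im}(z-\lambda)^{-1}dy$. With $w=\tilde x+iu$, this gives the exact formula
$$\sum_{i,j}\Big(\frac{\Psi(\lambda_i)-\Psi(\lambda_j)}{\lambda_i-\lambda_j}\Big)^2=\frac12\iint\operatorname{Re}\big[\Pi(z,\bar w)^2-\Pi(z,w)^2\big]\,dy\,du, \tag{5.4}$$
where the terms $i=j$ are squared derivatives.

Put $\epsilon=(y+u)/d+\nu(y)+\nu(u)$. From $G_0=(W'\mp ib)/2$ and $|G_0'|\lesssim b/d$ we get
$$|\Pi(z,\bar w)|\le\frac{b(1+C\epsilon)}{y+u},\qquad|\Pi(z,w)|\le\frac{Cb\,\epsilon}{y+u}.$$
For the second bound, use Cauchy's estimate for $M$ when $|y-u|\le\max(y,u)/8$.

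Since $\int(y+u)^{-2}du\le1/y$, the sum (5.4) is at most
$$\tfrac12b^2\log(y_1/y_0)+Cb^2(1+Z).$$
Finally $\frac\beta4\cdot\alpha^2\cdot\frac{b^2}2=\frac2\beta$. This proves (5.2).

*Step 3: conclusion.* Choose $r_0$ so large that $\|e^{C(Z+Z')}\|_2\lesssim1$. Let $J,J'$ be the intervals over which $\tilde x,\tilde x'$ range. The variables $Z,Z'$ do not depend on $\tilde x,\tilde x'$. So (5.1), (5.2) and (2.1) give, for $|t|\le h_*$ and $|t'|\le h_*'$,
$$\iint_{J\times J'}|\rho_2(\tilde x+it,\tilde x'+it')|\,d\tilde x\,d\tilde x'\lesssim(rr')^{2/\beta}\,\mathbb E\big[\mathcal N(J)\mathcal N(J')e^{C(Z+Z')}\big]\lesssim(rr')^{2/\beta}.$$
By the mean value inequality, $|\rho_2(x+\zeta,x'+\zeta')|\lesssim bb'(rr')^{2/\beta}$ whenever $|\operatorname{Re}\zeta|\le1/(2b)$, $|\operatorname{Im}\zeta|\le h_*-2/b$, and likewise for $\zeta'$.

For $|\zeta|\lesssim\log r$ we have
$$\xi^{-1}(\tau+\zeta)=x+\frac\zeta b+O\Big(\frac{\log^2r}{br}\Big).$$
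The lemma follows on taking $C_1$, and then $r_1$, large. ∎

**Proposition 11.** Let $I,I'$ be shells of scales $L,L'$, and put $n=n_L$, $n'=n_{L'}$. Let $\hat g_I$ be bounded, rapidly decaying and supported in $[1-\delta_I,\infty)$, with $0<\delta_I\le1/4$. Put
$$\gamma_I=\frac12-\frac2\beta+\frac{4\delta_I}\beta,\qquad X_I=X(\chi_I\,g_I(\xi)),$$
and likewise for $I'$. Then
$$|\mathbb E[X_I\overline{X_{I'}}]|\lesssim\|g_I\|_{H^{1/2}}\|g_{I'}\|_{H^{1/2}}\times\begin{cases}\displaystyle\sum_{1\le r\lesssim n,\ r\text{ dyadic}}r^{\gamma_I+\gamma_{I'}},&I\cap I'\ne\emptyset,\\[3mm] n^{\gamma_I}\,n'^{\,\gamma_{I'}},&I\cap I'=\emptyset.\end{cases}$$

*Proof.* Let $\vartheta(\tau,\tau')$ be a smooth cutoff with $|\partial_\tau^j\partial_{\tau'}^l\vartheta|\lesssim r^{-j}r'^{-l}$, and suppose Lemma 10 applies on its support. Extend $\vartheta$ by its Taylor polynomial of large degree $P$ in each imaginary direction.

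Use Stokes' formula in each variable to move $\tau$ to $\tau-ih(r)$ and $\tau'$ to $\tau'+ih(r')$. The $\bar\partial$ derivative in the first variable costs a factor $O(h(r)^Pr^{-P-1})$, and similarly in the second. We obtain
$$\Big|\iint\vartheta\,R\,g_I(\tau)\overline{g_{I'}(\tau')}\Big|\lesssim(rr')^{2/\beta}\iint_{\operatorname{supp}\vartheta}g_I^\sharp(\tau)\,g_{I'}^\sharp(\tau'), \tag{5.5}$$
where
$$g_I^\sharp(\tau)=|g_I(\tau-ih(r))|+r^{-P/2}\int_0^{h(r)}|g_I(\tau-it)|\,dt.$$
For $P$ large, Plancherel gives $\|g_I^\sharp\|_{L^2}\lesssim r^{-4(1-\delta_I)/\beta}\|g_I\|_{L^2}$.

*Disjoint shells.* Their images under $\xi$ are at distance $\gtrsim\max(n,n')$. Apply (5.5) with $\vartheta=\chi_I\otimes\chi_{I'}$, $r=n$ and $r'=n'$; this is allowed once $n_0\ge r_1$. Cauchy–Schwarz gives the stated bound.

*Intersecting shells.* Here $n\asymp n'$. Split $\chi_I\otimes\chi_{I'}$ smoothly into a part with $|\tau-\tau'|\le r_1$ and parts with $|\tau-\tau'|\asymp r$, for dyadic $r$ with $r_1\le r\lesssim n$. By (5.5) with $r'=r$ and Schur's test, the part at distance $r$ contributes $\lesssim r^{\gamma_I+\gamma_{I'}}\|g_I\|_{L^2}\|g_{I'}\|_{L^2}$.

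There remain the pairs of particles at bounded distance in $\xi$, including the terms $i=j$. For any interval $J$, Hölder's inequality gives
$$\|X(|u|1_J)\|_2\le\Big(\int_J|u|^4\rho_1\Big)^{1/4}\big(\mathbb E\,\mathcal N(J)^3\big)^{1/4}. \tag{5.6}$$
Take $u=\chi_Ig_I(\xi)$ and let $\xi(J)$ be a unit interval. By Lemma 1, (2.1) and Sobolev embedding, the right side is $\lesssim\|g_I\|_{H^{1/2}(\xi(J))}$. Summing over pairs of unit intervals at bounded distance gives $O(\|g_I\|_{H^{1/2}}\|g_{I'}\|_{H^{1/2}})$. ∎

## 6. Proof of part (i)

If β < 4, we may assume $s=1/2$. If β ≥ 4, we may assume $1/2<s<1$ and $s\ge1-2/\beta$. By density, it suffices to prove (1.1) for smooth $f$.

Write $[f]_{s,I}$ for the Gagliardo seminorm on $I$. The shells have bounded overlap, so $\sum_I[f]_{s,I}^2\lesssim\|f\|_{H^s}^2$.

**Decomposition in space.** Let $c_I$ be the mean of $f$ on $I$. Let $I_0$ be the central shell, and let $L_*\asymp N^{-2/3}$ be the smallest scale.

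For $I\ne I_0$, let $\Phi_I$ be the edge bump with the same edge and scale. Let $I^+$ be the next larger shell at that edge, or $I_0$ if $I$ has scale $L_0$. Fix $\Phi_0\in C_c^\infty(K)$ equal to 1 on $[A-2L_0,B+2L_0]$, and put
$$f^\flat=c_{I_0}\Phi_0+\sum_{I\ne I_0}(c_I-c_{I^+})\Phi_I .$$
The fractional Poincaré inequality gives $|c_{I_0}|^2+\sum|c_I-c_{I^+}|^2\lesssim\|f\|_{H^{1/2}}^2$.

Define cutoffs $\vartheta_I$ on $[A,B]$, extended by zero, as follows.

* For the central shell, $\vartheta_{I_0}$ is 1 minus the two edge bumps of scale $L_0$.
* For any other shell of scale $L>L_*$, $\vartheta_I$ is $\Phi_I$ minus the next smaller bump.
* For the two shells of scale $L_*$, $\vartheta_I=0$.

Put $f_I=\vartheta_I(f-c_I)$, so that $f_I=\chi_If_I$. Define $f^e$ by
$$f=f^\flat+\sum_If_I+f^e .$$

**The remainder $f^e$.** This function is supported in $K$ and vanishes on $[A+2L_*,B-2L_*]$. Where $\max(d(x),L_*)\asymp L\le L_0$, the value $f^\flat(x)$ is a convex combination of means $c_I$ over shells of scale $\asymp L$ at the nearer edge. By the scale-invariant Sobolev–Poincaré inequality, the integral of $|f^e|^4$ over this region is $\lesssim L\|f\|_{H^{1/2}}^4$. Farther out, the ordinary Sobolev inequality applies.

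Cover the support of $f^e$ by intervals $J$ of length $L_*$. If $J$ is at distance about $jL_*$ from the nearer edge, then Lemma 1, (2.1) and (b) give
$$\int_J|f^e|^4\rho_1\lesssim(1+j)^{C}\|f\|_{H^{1/2}}^4,\qquad\mathbb E\,\mathcal N(J)^3\lesssim(1+j)^Ce^{-cj^{3/4}}.$$
Summing (5.6) over these intervals yields $\|X(f^e)\|_2\lesssim\|f\|_{H^{1/2}}$.

**Decomposition in frequency.** Let $I$ have scale $L$. Put $n=n_L$ and $F_I=f_I\circ\xi^{-1}$. After rescaling $x$ by $L$ and $\xi$ by $n$, the maps $\xi|_I$ are uniformly smooth diffeomorphisms. Together with the Poincaré inequality, this gives
$$a_I^2:=\frac1n\int(1+n|\omega|)^{2s}|\hat F_I(\omega)|^2d\omega\lesssim L^{2s-1}[f]_{s,I}^2. \tag{6.1}$$

Choose $\delta_I=(4-\beta)/16$ if β < 4, and $\delta_I=1/\log n$ if β ≥ 4. Using sharp Fourier cutoffs, write
$$F_I=\sum_{k\text{ dyadic}}F_{I,k}+2\operatorname{Re}g_I .$$
Here $F_{I,1}$ carries the frequencies $|\omega|<2/n$. For $k\ge2$, $F_{I,k}$ carries $k/n\le|\omega|<\min(2k/n,1-\delta_I)$. The function $g_I$ carries $\omega\ge1-\delta_I$.

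With $m_{I,k}=n^{-1/2}\|F_{I,k}\|_{L^2}$, we have
$$\sum_kk^{2s}m_{I,k}^2\lesssim a_I^2,\qquad\|g_I\|_{H^{1/2}}\lesssim n^{1/2-s}a_I .$$

**Low frequencies.** Each $\chi_IF_{I,k}(\xi)$ is an atom of size $m_{I,k}$. For $k>\sqrt n$ we assign it the larger size $\delta_I^{-3}m_{I,k}$. In this range $\delta_I^{-6}k\lesssim k^{2s}$, for either choice of $\delta_I$.

Each $(c_I-c_{I^+})\Phi_I$ is an atom of frequency 1 and size $|c_I-c_{I^+}|$. Proposition 7, together with (c) for $\Phi_0$, gives
$$\operatorname{Var}X\Big(f^\flat+\sum_{I,k}\chi_IF_{I,k}(\xi)\Big)\lesssim\|f\|_{H^{1/2}}^2+\sum_Ia_I^2\lesssim\|f\|_{H^s}^2 .$$

**High frequencies.** If β < 4, then $\gamma_I=-(4-\beta)/(4\beta)<0$. If β ≥ 4, then $r^{\gamma_I}\lesssim r^{1/2-2/\beta}\le r^{s-1/2}$ for $1\le r\lesssim n$, and $s>1/2$. In both cases the dyadic sum in Proposition 11 is $O(n^{2s-1})$.

Each shell meets $O(1)$ others. Writing $n_I$ for the value of $n$ on $I$, we get
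$$\Big\|\sum_IX_I\Big\|_2^2\lesssim\sum_Ia_I^2+\Big(\sum_In_I^{\gamma_I+1/2-s}a_I\Big)^2 .$$
For β < 4, the weights $n_I^{\gamma_I}$ decay geometrically. For β ≥ 4, the weights are bounded, and $\sum a_I\lesssim\|f\|_{H^s}$ by (6.1). This proves (1.1).

**The limit.** For smooth $f$, (1.1) and (c) give $\sigma(f)\lesssim\|f\|_{H^s}$. Each coefficient $f_k$ is continuous on $H^{1/2}\subset L^4$. So Fatou's lemma extends this bound to $f\in H^s$.

Now approximate $f$ in $H^s$ by smooth functions $f^{(j)}$ supported in a fixed compact set. Then
$$\sup_N\operatorname{Var}X(f-f^{(j)})\to0\qquad\text{and}\qquad\sigma(f^{(j)})\to\sigma(f).$$
Convergence of the variance and convergence in law both follow from (c). ∎

## 7. Proof of part (ii)

### 7.1 The density oscillates at the lattice frequency

For Gaussian ensembles with even β, oscillations of the following size were computed in [DF].

**Proposition 12.** Let β > 2 and $x_0\in(A,B)$. Let $\chi\ge0$ be smooth, not identically zero, and supported sufficiently close to $x_0$. Then
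$$\liminf_{N\to\infty}N^{2/\beta-1}\,|\mathbb EX(\chi e^{-i\xi})|>0 .$$

*Proof.* Put $\kappa=2/\beta<1$, $t=b(x)\eta$ and $S=\operatorname{Re}\xi(w)=(\xi(z)+\xi(w))/2$. Fix a small $\epsilon>0$, and let $N\ge\epsilon^{-2}$. Constants below do not depend on $\epsilon$ unless indicated.

We apply Lemma 3 to $\varphi=e^{-iS}a$, where
$$a=\theta(\eta/\epsilon)\Big(\chi(x)\psi_\kappa(t)+\frac{4i}{\beta b(x)}\chi'(x)\,e^{-t}\,t\log t\Big).$$
We have $(\partial_x+i\partial_\eta)S=b(z)$ and $S_x=\operatorname{Re}b(w)$. Therefore
$$e^{iS}\mathcal L^t\varphi=(\partial_x+i\partial_\eta)^2a-2ib(z)(a_x+ia_\eta)-2ib'(z)a+\frac4{\beta\eta}\big(a\operatorname{Re}b(w)+ia_x\big).$$
The leading part is $-a_{\eta\eta}+2b(x)a_\eta+4b(x)a/(\beta\eta)$. By (3.2), it annihilates $\psi_\kappa(t)$. The singular part of $a_x/\eta$ cancels against the $t\log t$ term, as in Lemma 6.

For the other terms use (3.3), the bound $\psi_\kappa\lesssim t^{-\kappa}$, and $b(z)-b(x)=O(N\eta)$. We obtain
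$$e^{iS}\mathcal L^t\varphi=2b(x)\chi(x)\psi_\kappa(t)\,\epsilon^{-1}\theta'(\eta/\epsilon)+O\big(Nt^{-\kappa}1_{\eta\le\epsilon}\big). \tag{7.1}$$

Take expectations in (3.1). The contributions are as follows.

* The error in (7.1) contributes $O((N\epsilon)^{1-\kappa})$.
* By Lemma 2 with $Y=1$, the term $\iint\varphi\,\mathcal L\Theta$ contributes $O(N\iint|\varphi|)=O((N\epsilon)^{1-\kappa})$.
* The term containing $M$ is $O(1)$. This follows as in (4.3), using $|e^{-i\xi(x-i\eta)}|\le e^{-cN\eta}$.
* The last two terms of (3.1) are deterministic oscillatory integrals. So is the pairing of the constant $-1$ with the main part of $\mathcal L^t\varphi$. Since $S_x\asymp N$, repeated integration by parts in $x$ shows that they are $O_\epsilon(1)$.

Next, $e^{-iS}\Theta=e^{-2i\Lambda(w)}$, where
$$\Lambda(w)=X(\arg(w-\cdot))-N\int\arg(w-\lambda)\,d\mu(\lambda).$$
Hence
$$4\pi\,\mathbb EX(\chi e^{-i\xi})=\iint2b\,\chi\,\psi_\kappa(b\eta)\,\frac{\theta'(\eta/\epsilon)}\epsilon\;\mathbb Ee^{-2i\Lambda(w)}\,dx\,d\eta+O((N\epsilon)^{1-\kappa})+O_\epsilon(1). \tag{7.2}$$

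For fixed $w$, inputs (b) and (c) give
$$\mathbb Ee^{-2i\Lambda(w)}=e^{-2i\mathbb E\Lambda(w)}\big(e^{-2\sigma_w^2}+o(1)\big),\qquad \sigma_w^2=\sigma^2(\arg(w-\cdot)).$$
Write $w=\frac{A+B}2+\frac{B-A}4(\zeta+\zeta^{-1})$ with $|\zeta|<1$. The coefficients $f_k$ of $\arg(w-\cdot)$ are $-2\operatorname{Im}(\zeta^k)/k$. Thus
$$\sigma_w^2=\frac1\beta\log\frac{|1-\zeta^2|}{1-|\zeta|^2},\qquad e^{-2\sigma_w^2}\asymp\eta^\kappa .$$

The gradient of $\mathbb E\Lambda(w)$ has modulus $|\mathbb EM(w)|$. By (2.2) with $F=1$, this is $O(1+1/(N\eta^2))=O(1)$ for $\epsilon/2\le\eta\le\epsilon$. So if $\epsilon$ and the support of $\chi$ are small, the phase $2\mathbb E\Lambda$ varies by less than 1 over the region of integration in (7.2).

The function $\theta'$ has constant sign there, and $b\,\psi_\kappa(b\eta)\,\eta^\kappa\asymp N^{1-\kappa}$. By dominated convergence, the integral in (7.2) has modulus at least $(c-o(1))N^{1-\kappa}$, with $c>0$ independent of $\epsilon$. Choose $\epsilon$ so that $C\epsilon^{1-\kappa}<c/2$. ∎

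### 7.2 Failure of tightness

We may take $J$ compact. Let $\mathcal B$ be the Banach space of functions in $H^s$, or in $C^s$, supported in $J$. Let $T_Nf=X(f)-\tilde X(f)$, where $\tilde X$ is an independent copy of $X$.

Suppose (ii) fails. Then $(T_Nf)_N$ is tight for every $f\in\mathcal B$. For each $\epsilon>0$, the closed sets
$$\{f:\ \sup_N\mathbb P(|T_Nf|>j)\le\epsilon/2\},\qquad j\ge1,$$
cover $\mathcal B$. By Baire's theorem one of them contains a ball. Taking differences and rescaling, we get
$$\sup_N\mathbb P\big(|T_Nf|>C_\epsilon\|f\|_{\mathcal B}\big)\le\epsilon\qquad\text{for all }f\in\mathcal B. \tag{7.3}$$
We contradict (7.3) in each of the three inadmissible cases.

**Case $s<1/2$.** By (c), (7.3) implies $\sigma(f)\lesssim\|f\|_{\mathcal B}$ for smooth $f$. But for $f=\chi(x)\cos kx$ we have $\sigma(f)\gtrsim k^{1/2}$ and $\|f\|_{\mathcal B}\lesssim k^s$.

**Case β > 4 and $s<1-2/\beta$.** Take $\chi$ as in Proposition 12, supported in $J$. Fix a nonreal $z$ close to $x_0$, and put
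$$f_N(x)=\chi(x)\,(z-x)\,\frac N{b(x)}\,e^{-i\xi(x)}.$$
The bounds (1.1) and (7.3) apply to its real and imaginary parts.

We have $f_N'(x)/(z-x)=-iN\chi e^{-i\xi}+O(1)$. So Proposition 12 gives $|\mathbb EH_{f_N}(z)|\gtrsim N^{2-2/\beta}$. Also $\|\mathcal D(z)\|_4\lesssim N$. By Jensen's inequality, (2.2) and Hölder's inequality,
$$\|T_Nf_N\|_{4/3}\ge\|X(f_N)-\mathbb EX(f_N)\|_{4/3}\gtrsim N^{1-2/\beta}.$$
On the other hand, (1.1) at the exponent $1-2/\beta$ gives $\|T_Nf_N\|_2\lesssim N^{1-2/\beta}$.

By the Paley–Zygmund inequality,
$$\mathbb P\big(|T_Nf_N|\ge cN^{1-2/\beta}\big)\ge c.$$
Since $\|f_N\|_{\mathcal B}\lesssim N^s=o(N^{1-2/\beta})$, this contradicts (7.3).

**Case β = 4 and $s=1/2$.** We use three known facts about the stationary $\mathrm{Sine}_4$ process $\Xi$ of intensity one.

* It is the limit in law of the points $N\varrho(x_0)(\lambda_i-x_0)$, for $x_0\in(A,B)$ [S3].
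* It is tail trivial [AS, Theorem 1.1], and hence mixing of all orders.
* We have $\operatorname{Var}\Xi(g)=\int\mathcal S(k)\,\big|\int g(x)e^{-2\pi ikx}dx\big|^2dk$, where $\mathcal S(k)=\frac{|k|}2-\frac{|k|}4\log\big|1-|k|\big|$ for $|k|\le2$ [F, Chapter 7].

For $g\in C_c^\infty$, write $[g]=[g]_{1/2,\mathbb R}$. Let $Tg=\Xi(g)-\tilde\Xi(g)$, with $\tilde\Xi$ an independent copy of $\Xi$.

Apply (7.3) to $g(N\varrho(x_0)(x-x_0))$, with $x_0$ in the interior of $J$. The seminorm $[g]$ is scale invariant, and the $L^2$ norm of the rescaled function tends to zero. Hence
$$\mathbb P(|Tg|>C[g])\le1/2\qquad\text{for all }g\in C_c^\infty .$$
Apply this in turn to $g_{m,R}=m^{-1/2}\sum_{j=1}^mg(\cdot-jR)$. As $R\to\infty$, we have $[g_{m,R}]\to[g]$. By mixing, $Tg_{m,R}$ converges in law to a normalized sum of $m$ independent copies of $Tg$.

Letting $m\to\infty$, the classical central limit theorem gives $\operatorname{Var}\Xi(g)\lesssim[g]^2$ for all $g\in C_c^\infty$. This is impossible, because $\mathcal S$ is unbounded near $k=1$. ∎
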